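# Finite-time implosion for the resistive MHD equations: a limit to non-linear stability

Claude

*Autonomous unpublished manuscript*

## Abstract

Entropy stable methods for the resistive magnetohydrodynamics (MHD) equations control mass, energy and entropy. Such control can be upgraded to mesh-independent pointwise bounds only if the equations themselves have bounded solutions. We prove that this fails for the three-dimensional periodic equations of an ideal gas with arbitrary constant positive viscosity, resistivity and heat conductivity. The result holds for $\gamma=5/3$, for $\gamma=7/5$ and for almost every $\gamma\in(1,1+2/\sqrt3)$.

First, we show that every smooth state with positive density and temperature can be modified in an arbitrarily small ball so that density, velocity and temperature become infinite in finite time. The initial magnetic field is arbitrary and is not modified, and no symmetry is assumed. Up to the singular time, the conserved variables and the entropy density stay arbitrarily close in $L^1$ to those of the given state. Second, we determine the electromagnetic structure of the singularity. The magnetic field remains Hölder continuous, while the current density blows up with an explicit profile if the field does not vanish at the singular point. Finally, we deduce that no convergent numerical method admits mesh-independent pointwise bounds for all smooth data.

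## 1. Introduction

The viscous, resistive and heat-conducting MHD equations are a standard fluid model for plasmas. Their solutions conserve mass, momentum and energy and satisfy an entropy inequality. Bohm et al. [1] put the dissipative terms into symmetric positive semi-definite form and built a discontinuous Galerkin method that inherits the entropy inequality on curved meshes. They stressed that entropy stability is weaker than non-linear stability and named the passage from one to the other as an open problem. Since then, discrete entropy inequalities for ideal MHD have been combined with positivity and with time discretization [2, 3], and error estimates have been proved for smooth solutions of hyperbolic systems [4, 5]. The strongest form of non-linear stability would be a pointwise bound that is independent of the mesh. This leads to a question about the model: *does a solution with smooth, strictly positive periodic data remain bounded?*

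Smooth solutions exist for a short time, and globally for small smooth perturbations of a constant state [6, 7]. Breakdown results such as [8, 9] use vacuum in the data and omit heat conduction or resistivity. Merle, Raphaël, Rodnianski and Szeftel [10, 11] found smooth self-similar implosions of the Euler equations and used them to prove blow-up for the barotropic Navier–Stokes equations. Their result was extended to $\gamma=7/5$ by Buckmaster et al. [12], to non-radial and periodic flows by Cao-Labora et al. [13], and to $\gamma=5/3$ by Shao et al. [14]. The closest earlier work is that of Gu and Huang [15], who recently constructed spherically symmetric implosions of a heat-conducting gas in $\mathbb R^3$. A smooth, spherically symmetric, divergence-free field is zero, so that class contains no magnetized flow.

The first contribution of this paper is a blow-up theorem for the full periodic MHD system with an arbitrary initial magnetic field (Theorem 1). The singularity can be placed at any point of any smooth state, at arbitrarily small cost in mass, energy and entropy. As far as we know, this is new even for zero magnetic field.

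The magnetic field needs a different argument from the fluid variables. The implosion has a length scale $L\to0$ and a velocity of size $L^{1-r}$, where $1<r<2$. The fluid Reynolds number tends to infinity because the density grows, so viscosity is a small perturbation. The magnetic Reynolds number has size $L^{2-r}$ and tends to zero, so resistivity dominates the induction equation. The second contribution is the analysis of this regime (Theorem 2). The field stays bounded in $C^\alpha$ for every $\alpha<2-r$, and to leading order the current is $v\times B/\eta$, where $\eta$ is the resistivity. For $\gamma=5/3$ the density and the current grow approximately like $(T-t)^{-0.63}$ and $(T-t)^{-0.21}$. The third contribution is the resulting obstruction for numerical methods (Corollary 2).

We take the Euler profiles from [10, 12, 13, 14]. The general strategy, in which repulsivity damps high derivatives and Brouwer's theorem removes finitely many unstable modes, is due to [11]; see also [12]. The use of the full derivative tensor without symmetry comes from [13], and weights adapted to the outgoing flow appear in [11, 13, 16]. What we add is the treatment of the induction equation and a single weighted energy in the physical variables. This energy covers the core, the temperature and an arbitrary surrounding state at once.

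Sec. 2 states the equations and the results that we quote. Sec. 3 constructs an approximate solution and suitable norms. Sec. 4 estimates the magnetic, dissipative and advective terms in turn and proves both theorems. Sec. 5 treats numerical approximations, and Sec. 6 concludes.

## 2. Continuous framework

### 2.1. Resistive MHD equations

Let $\Omega=\mathbb R^3/\mathbb Z^3$, with coordinates $x\in[-\frac12,\frac12)^3$. Fix $\gamma>1$ and $\mu,\eta,\kappa>0$. With $D=\partial_t+v\cdot\nabla$, $p=\rho\theta$ and $J=\operatorname{curl}B$, the equations are

$$
\begin{aligned}
&D\rho+\rho\operatorname{div}v=0,\qquad \rho Dv+\nabla p=\operatorname{div}\tau+J\times B,\\
&\tfrac1{\gamma-1}\rho D\theta+p\operatorname{div}v=\kappa\Delta\theta+\tau:\nabla v+\eta|J|^2,\\
&\partial_tB-\operatorname{curl}(v\times B)=\eta\Delta B,\qquad \operatorname{div}B=0,
\end{aligned}\tag{2.1}
$$

where $\tau=\mu(\nabla v+\nabla v^T-\frac23(\operatorname{div}v)I)$. The conserved variables and the entropy density are

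$$
\mathbf u=\Big(\rho,\ \rho v,\ \frac p{\gamma-1}+\frac{\rho|v|^2+|B|^2}2,\ B\Big),\qquad S(\mathbf u)=-\frac{\rho\log(p\rho^{-\gamma})}{\gamma-1}.
$$

A smooth solution of (2.1) also solves the divergence-cleaning system of [1], for any cleaning parameters, with the cleaning variable equal to zero.

A *smooth state* is a $C^\infty$ state on $\Omega$ with $\rho,\theta>0$ and $\operatorname{div}B=0$. We use the standard local theory [6, 7]. Each smooth state generates a unique smooth solution on a maximal time interval, and on compact subintervals the solution depends continuously on the data. It continues past a finite time if $(\log\rho,v,\log\theta,B)$ is bounded in $H^k$ up to that time, for some $k\ge4$.

### 2.2. Symmetric form of the fluid equations

Set $a=\log\rho$, $b=\log\theta$ and $W=(a,v,b)$, and let $c=\sqrt{\gamma\theta}$ be the sound speed. For a triple $z=(z_a,z_v,z_b)$ define

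$$
\begin{aligned}
N_\theta z&=\big(\operatorname{div}z_v,\ \theta\nabla(z_a+z_b),\ (\gamma-1)\operatorname{div}z_v\big),\\
\mathcal Lz&=\big(0,\ \mu\Delta z_v+\tfrac\mu3\nabla\operatorname{div}z_v,\ (\gamma-1)\kappa\Delta z_b\big).
\end{aligned}
$$

The first three equations of (2.1) become $DW+N_\theta W=F$, where

$$
F=e^{-a}\Big[\mathcal LW+\Big(0,\ J\times B,\ (\gamma-1)\big(\kappa|\nabla b|^2+\theta^{-1}(\tau:\nabla v+\eta|J|^2)\big)\Big)\Big].\tag{2.2}
$$

The entropy Hessian per unit mass gives the quadratic form

$$
|z|_\theta^2=z_a^2+\theta^{-1}|z_v|^2+(\gamma-1)^{-1}z_b^2,
$$

with inner product $\langle\cdot,\cdot\rangle_\theta$. We write $\nabla^jz=(\partial_Iz)_I$, where $I$ runs through $\{1,2,3\}^j$, and inner products of such tensors are summed over $I$. The smallest eigenvalue of the symmetric part of a matrix $M$ is denoted by $\lambda(M)$.

**Lemma 1** (Local energy inequalities). *Let $v$ and $\theta=e^b$ be any smooth functions.*

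*(a) We have $2|z_a+z_b||z_v|\le c|z|_\theta^2$. If $Dz+N_\theta z=f$, then*

$$
\partial_t|z|_\theta^2+\operatorname{div}\big(v|z|_\theta^2+2(z_a+z_b)z_v\big)\le(|\operatorname{div}v|+|Db|)|z|_\theta^2+2\langle z,f\rangle_\theta .
$$

*(b) Let $\Gamma_jz$ be the sum of the terms in the Leibniz expansion of $\nabla^j(v\cdot\nabla z+N_\theta z)$ in which exactly one derivative falls on $v$ or $\theta$. Then*

$$
\langle\nabla^jz,\Gamma_jz\rangle_\theta\ge j\,\big(\lambda(\nabla v)-|\nabla c|\big)\,|\nabla^jz|_\theta^2 .
$$

*Proof.* The first inequality follows from $(z_a+z_b)^2\le\gamma(z_a^2+z_b^2/(\gamma-1))$. The second follows from the identities

$$
\langle z,N_\theta z\rangle_\theta=\operatorname{div}((z_a+z_b)z_v),\qquad D|z|_\theta^2=2\langle z,Dz\rangle_\theta-\theta^{-1}|z_v|^2Db .
$$

For (b), write $z'=\partial_{I'}z$ with $I'\in\{1,2,3\}^{j-1}$. By the symmetry of $\nabla^jz$, the left side equals

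$$
j\sum_{I'}\sum_{i,l}\Big(\partial_iv^l\,\langle\partial_iz',\partial_lz'\rangle_\theta+\theta^{-1}\partial_i\theta\;\partial_i(z'_v)^l\;\partial_l(z'_a+z'_b)\Big).
$$

The first part is at least $j\lambda(\nabla v)|\nabla^jz|_\theta^2$. By Cauchy–Schwarz and (a), the second is at most $j\theta^{-1}|\nabla\theta|\frac c2|\nabla^jz|_\theta^2=j|\nabla c||\nabla^jz|_\theta^2$ in absolute value. ∎

Integrating (a) against a smooth weight $\omega>0$ on $\Omega$ gives

$$
\frac d{dt}\int\omega|z|_\theta^2\le\int\big(D\omega+c|\nabla\omega|+\omega|\operatorname{div}v|+\omega|Db|\big)|z|_\theta^2+2\int\omega\langle z,f\rangle_\theta .\tag{2.3}
$$

### 2.3. Self-similar Euler profiles

Put $n=2/(\gamma-1)$. An *admissible profile* consists of a number $r\in(1,2)$, a smooth radial vector field $U$ and a smooth radial function $\Sigma$ on $\mathbb R^3$ such that

$$
(r-1)U+(y+U)\cdot\nabla U+n\Sigma\nabla\Sigma=0,\qquad (r-1)\Sigma+(y+U)\cdot\nabla\Sigma+\tfrac1n\Sigma\operatorname{div}U=0,\tag{2.4}
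$$

$$
|\nabla^jU|+|\nabla^j\Sigma|\lesssim_j(1+|y|)^{1-r-j}\quad(j\ge0),\qquad \Sigma\gtrsim(1+|y|)^{1-r},\tag{2.5}
$$

$$
1+\lambda(\nabla U)-|\nabla\Sigma|\ge\nu_0>0,\tag{2.6}
$$

$$
n(r-1)>2-r,\qquad (n+2)(r-1)<3.\tag{2.7}
$$

Condition (2.6) combines the radial and angular repulsivity conditions of [13]. We quote the following existence results; the function called $S$ in [13, 14] is $n\Sigma$.

- For $\gamma=5/3$, profiles satisfying (2.4)–(2.6) exist for a sequence of exponents $r$ that tends to $3-\sqrt3$ from below [14, Theorem 1.1]. Here (2.7) reads $5/4<r<8/5$, so all but finitely many of them are admissible.
- For $\gamma=7/5$ [12] and for almost every $\gamma\in(1,1+2/\sqrt3)$ [10], there are profiles satisfying (2.4)–(2.6) and the first inequality in (2.7); see [13, Sec. 1.3]. The second inequality holds throughout the range of $r$ in these works [15, Proposition 1.1].

These results rely in part on computer assistance. No further computation is used below.

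Fix an admissible profile and $T>0$. Let $L(t)=(r(T-t))^{1/r}$ and $L_0=L(0)$, so that $\dot L=-L^{1-r}$. Define

$$
v_E=L^{1-r}U(x/L),\qquad c_E=L^{1-r}\Sigma(x/L),\qquad \theta_E=c_E^2/\gamma,\qquad \rho_E=\theta_E^{n/2}.\tag{2.8}
$$

By (2.4), $W_E=(\log\rho_E,v_E,\log\theta_E)$ solves $D_EW_E+N_{\theta_E}W_E=0$, where $D_E=\partial_t+v_E\cdot\nabla$. At $y=0$, (2.4) gives $\operatorname{div}U(0)=-n(r-1)$, so $U\not\equiv0$.

## 3. Approximate solution and adapted norms

Throughout, $L_0\le1$. Unless stated otherwise, the constants $C$ and those in $\lesssim$ and $\asymp$ are independent of $L_0$ and $t$.

### 3.1. The local length scale

Write $R=|y|$. Choose $M\ge1$ such that, for $R\ge1$,

$$
(|U|+\Sigma)/R\le MR^{-r},\qquad \lambda(\nabla U)-|\nabla\Sigma|\ge-MR^{-r}.
$$

Set $R_0=(6M)^{1/r}$ and $R_1=2R_0$. Choose a smooth function $g$ with $g=0$ on $[0,R_0]$ and $0\le g\le1-3MR^{-r}$ for $R\ge R_0$, where the upper bound is attained for all $R\ge R_1$. Let $d(x)$ equal $|x|$ for $|x|\le\frac14$, be at least $\frac14$ elsewhere, and be smooth on $\Omega\setminus\{0\}$. Define

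$$
\varphi(R)=\exp\int_0^R\frac{g(R')}{R'}\,dR',\qquad \Lambda(x,t)=L\,\varphi\big(d(x)/L\big),\qquad \zeta=(L/\Lambda)^r\in(0,1].
$$

We have $\varphi\asymp1+R$ and $\partial_t\log\Lambda=L^{-r}(g(d/L)-1)$. Thus $\Lambda$ is smooth and

$$
\Lambda\asymp L+|x|,\qquad|\nabla\Lambda|\lesssim1,\qquad|\partial_t\Lambda|\lesssim\Lambda^{1-r},\qquad |\nabla\zeta|\lesssim\Lambda^{-1},\qquad|\partial_t\zeta|\lesssim\Lambda^{-r}.\tag{3.1}
$$

**Lemma 2** (Behavior of the weights along sound rays). *There is $\nu>0$, depending only on the profile, such that for $|x|\le\frac14$*

$$
\frac{D_E\Lambda+c_E|\nabla\Lambda|}{\Lambda}-\lambda(\nabla v_E)+|\nabla c_E|\le-\nu\Lambda^{-r},\qquad
D_E\zeta+c_E|\nabla\zeta|\le-\nu\Lambda^{-r}\mathbf 1_{\{|x|\ge R_1L\}} .
$$

*Proof.* With $y=x/L$, the first expression is at most $L^{-r}$ times

$$
g\Big(1+\frac{|U|+\Sigma}R\Big)-\big(1+\lambda(\nabla U)-|\nabla\Sigma|\big).
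$$

For $R\le R_0$ this is at most $-\nu_0$. For $R\ge R_0$ it is at most

$$
(1-3MR^{-r})(1+MR^{-r})-1+MR^{-r}\le-MR^{-r}.
$$

This gives the first bound, since $\Lambda^{-r}=L^{-r}\varphi^{-r}$.

The second expression is at most $-rg\Lambda^{-r}(1-(|U|+\Sigma)/R)$. Where $g\ne0$ we have $(|U|+\Sigma)/R\le\frac16$, and $g\ge\frac12$ for $R\ge R_1$. ∎

### 3.2. Weighted norms

Let $Q_x$ be the ball with center $x$ and radius $c_1\Lambda(x)$. The constant $c_1$ is so small that this radius and $c_1\|\nabla\Lambda\|_\infty$ are at most $\frac14$. Set

$$
[f]_j^2(x)=\sum_{i\le j}\frac{\Lambda(x)^{2i}}{|Q_x|}\int_{Q_x}|\nabla^if|^2,\qquad \|f\|_{j,\alpha}^2=\int_\Omega\Lambda^{\alpha-3}[f]_j^2\,dx .
$$

For triples we measure the velocity in units of the sound speed:

$$
[z]_j=[z_a]_j+\Lambda^{r-1}[z_v]_j+[z_b]_j .
$$

On $Q_x$ the function $\Lambda$ is comparable to $\Lambda(x)$. By Fubini's theorem, the integral of a non-negative function is therefore comparable to the integral of its averages over the balls $Q_x$. In particular,

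$$
\|f\|_{j,\alpha}^2\asymp\sum_{i\le j}\int\Lambda^{\alpha-3+2i}|\nabla^if|^2,\qquad [f]_j\lesssim\Lambda^{-\alpha/2}\|f\|_{j,\alpha}.\tag{3.2}
$$

The quantity $[f]_j$ is a rescaled $H^j$ norm on the unit ball. The Sobolev, interpolation and Moser inequalities on that ball give

$$
\sup_{Q_x}\Lambda^i|\nabla^if|\lesssim[f]_{i+2},\qquad [f]_i\lesssim[f]_0^{1-i/j}[f]_j^{i/j}\quad(i\le j),\tag{3.3}
$$

$$
\Lambda^{i+i'}\big[\,|\nabla^if_1|\,|\nabla^{i'}f_2|\,\big]_0\lesssim[f_1]_2[f_2]_j+[f_1]_j[f_2]_2\quad(i+i'\le j),\tag{3.4}
$$

$$
\|f\|_{j-1,\alpha}^2\le\epsilon\int\Lambda^{\alpha-3+2j}|\nabla^jf|^2+C_\epsilon\|f\|_{0,\alpha}^2\quad(\epsilon>0).\tag{3.5}
$$

If $j\ge2$ and $[f]_j\lesssim1$, then (3.4) also yields $[e^f-1]_j\lesssim[f]_j$ and $[e^f-1-f]_j\lesssim[f]_j^2$. Finally,

$$
\int_\Omega\Lambda^{\alpha-r-3}dx\lesssim L^{\alpha-r},\qquad\int_0^TL^{\alpha-r}dt=L_0^\alpha/\alpha\qquad(0<\alpha<r).\tag{3.6}
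$$

### 3.3. Gluing the profile into a given state

Let $(W_0,B_0)$ be any smooth state and let $0<\ell\le\frac18$. Choose a smooth radial cutoff $0\le\chi\le1$ that equals $1$ for $|x|\le\ell$ and $0$ for $|x|\ge2\ell$. Assume $2R_1L_0\le\ell$ and set

$$
\bar W=\chi W_E+(1-\chi)W_0,\qquad \mathcal R=\partial_t\bar W+\bar v\cdot\nabla\bar W+N_{\bar\theta}\bar W,
$$

with $\bar\rho=e^{\bar a}$ and $\bar\theta=e^{\bar b}$. By (2.5),

$$
\bar\rho\asymp\Lambda^{-n(r-1)},\qquad\bar\theta\asymp\Lambda^{2-2r},\qquad|\bar v|\lesssim\Lambda^{1-r},\qquad[\nabla\bar W]_j\lesssim_j\Lambda^{-1}.\tag{3.7}
$$

The residual $\mathcal R$ vanishes for $|x|\le\ell$. All its spatial derivatives are bounded uniformly in $L_0$ and $t$, because the Euler equations express $\partial_tW_E$ through spatial derivatives.

For a solution of (2.1), the error $w=W-\bar W$ satisfies

$$
Dw+N_\theta w=-H+F-\mathcal R,\qquad H=w_v\cdot\nabla\bar W+\big(0,\ \bar\theta(e^{w_b}-1)\nabla(\bar a+\bar b),\ 0\big).\tag{3.8}
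$$

### 3.4. Linearization in the core

On the fixed ball $Q=\{|y|<R_1\}$ put

$$
s=\log(L_0/L),\qquad z(y,s)=(w_a,L^{r-1}w_v,w_b)(Ly,t),\qquad\Theta=\Sigma^2/\gamma .
$$

Then (3.8) becomes $\partial_sz=\mathcal Az+f$, where

$$
\begin{aligned}
\mathcal Az&=-(y+U)\cdot\nabla z-N_\Theta z-\mathcal Kz,\\
\mathcal Kz&=\big(n\,z_v\cdot\nabla\log\Sigma,\ (r-1)z_v+z_v\cdot\nabla U+nz_b\Sigma\nabla\Sigma,\ 2z_v\cdot\nabla\log\Sigma\big),\\
f&=L^r(0,L^{r-1}F_v,F_b)-z_v\cdot\nabla z\\
&\quad-\big(0,\ \Theta(e^{z_b}-1)\nabla(z_a+z_b)+n(e^{z_b}-1-z_b)\Sigma\nabla\Sigma,\ 0\big).
\end{aligned}\tag{3.9}
$$

**Lemma 3** (Finitely many unstable directions). *There are $m\ge3$ and $\sigma_0>0$, depending only on the profile, with the following properties.*

*(a) Without boundary conditions, $\partial_sz=\mathcal Az$ defines a strongly continuous semigroup $e^{s\mathcal A}$ on $X=H^m(Q)$. Smooth solutions of $\partial_sz=\mathcal Az+f$ on $\bar Q$ obey Duhamel's formula.*

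*(b) There is a finite-rank projection $\Pi$, commuting with the semigroup, such that $\|e^{s\mathcal A}(1-\Pi)\|\lesssim e^{-\sigma_0s}$. The generator $A_u$ of the restriction to $X_u=\Pi X$ has only eigenvalues with non-negative real part.*

*Proof.* Apply Lemma 1 with velocity $y+U$ and temperature $\Theta$. On $\partial Q$ we have $|U|+\Sigma<R_1$, so the outward energy flux is non-negative. Hence solutions in $Q$ are unique, and for $f=0$ they satisfy $\|z(s)\|_{L^2}\le Ce^{Cs}\|z(0)\|_{L^2}$.

For existence, extend the data and the source to $\mathbb R^3$ and make the coefficients constant outside a larger ball. Solve the resulting linear symmetric hyperbolic system and restrict the solution to $Q$. By uniqueness, the result does not depend on the extensions. This proves (a).

Next apply both parts of Lemma 1 to $Z=\nabla^mz$, first for smooth data. By (2.6),

$$
\frac d{ds}\int_Q|Z|_\Theta^2\le(C'-2m\nu_0)\int_Q|Z|_\Theta^2+C_m\|z\|_{H^m}\|z\|_{H^{m-1}},
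$$

with $C'$ independent of $m$. Fix $m\ge3$ with $2m\nu_0\ge C'+3$. By interpolation, the right side is at most $-2\int_Q|Z|_\Theta^2+C\|z\|_{L^2}^2$. Consequently, for all $z\in X$,

$$
\|e^{s\mathcal A}z\|_X\le Ce^{-s}\|z\|_X+Ce^{Cs}\|z\|_{L^2}.
$$

The embedding $X\subset L^2(Q)$ is compact. For each $s$ there is thus a closed subspace of finite codimension on which $\|z\|_{L^2}\le e^{-(C+1)s}\|z\|_X$. So $e^{s\mathcal A}$ lies within $2Ce^{-s}$ of a finite-rank operator, and the semigroup is quasi-compact.

The generator of a quasi-compact semigroup has finitely many spectral points with non-negative real part. Each is a pole of finite algebraic multiplicity, and the semigroup decays exponentially on the complementary spectral subspace [17, Sec. V.3]. Let $\Pi$ be the spectral projection of these points. It is real because they form a set invariant under conjugation. ∎

## 4. Implosion for the resistive MHD equations

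We fix the exponents

$$
\delta=\min\{1,\,n(r-1)+r-2\},\qquad\sigma=\tfrac14\min\{\sigma_0,\delta,r-1,2-r\},\qquad\beta=\delta-2\sigma\in[2\sigma,1).
$$

We also fix an integer $k$ with

$$
k\ge\frac{m+2}{r-1},\qquad 2k\nu\ge C_0+3,\tag{4.1}
$$

where $C_0$ is the constant of Appendix A, which depends only on the profile. Constants may now depend on the profile, on $\mu,\eta,\kappa,W_0,\ell$, and on an upper bound for $\|B_0\|_{C^{k+1}}$. The scale $L_0$ is chosen last and is sufficiently small.

In Secs. 4.1–4.3 we consider a smooth solution on $[0,t_1]$, $t_1<T$, with $B(0)=B_0$ and

$$
\|w(t)\|_{k,-2\sigma}\le L_0^{\sigma/4}\qquad(0\le t\le t_1).\tag{H}
$$

No constant depends on $t_1$. From (3.2), (3.4) and (3.7) we obtain $\rho\asymp\bar\rho$, $\theta\asymp\bar\theta$ and

$$
\begin{gathered}
{}[w]_k\lesssim L_0^{\sigma/4}\Lambda^\sigma,\qquad[v]_k\lesssim\Lambda^{1-r},\qquad[\nabla W]_{k-1}\lesssim\Lambda^{-1},\\
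[\theta^{-1}]_k\lesssim\Lambda^{2r-2},\qquad[e^{-a}]_k\lesssim e^{-a}\lesssim\Lambda^{2+\delta-r}.
\end{gathered}\tag{4.2}
$$

### 4.1. Estimates for the induction equation

**Lemma 4** (Control of the magnetic field by resistivity). *Under (H),*

$$
\|B-B_0\|_{L^\infty}\lesssim L_0^{1-r/2},\qquad[B]_k\lesssim\Lambda^{-1},\qquad[B]_{m+1}\lesssim\Lambda^{1-r},\qquad\int_0^{t_1}\|B\|_{k,\beta-r}^2\,dt\lesssim L_0^\beta .
$$

*Proof.* The difference $Y=B-B_0$ vanishes initially and solves

$$
\partial_tY-\eta\Delta Y=\operatorname{curl}P,\qquad P=v\times B-\eta\operatorname{curl}B_0 .
$$

By (4.2), $\|P\|_\infty\lesssim(T-t)^{1/r-1}(1+\|Y\|_\infty)$. Let $Y_*=\sup_{[0,t_1]}\|Y\|_\infty$. The heat kernel bound $\|\nabla e^{\eta h\Delta}\|_{L^\infty\to L^\infty}\lesssim h^{-1/2}$ gives

$$
\|Y(t)\|_\infty\lesssim(1+Y_*)\int_0^t(t-t')^{-1/2}(T-t')^{1/r-1}dt'\lesssim(1+Y_*)\,T^{1/r-1/2}.
$$

Here we used $T-t'\ge t-t'$ and $r<2$. Since $T^{1/r-1/2}\asymp L_0^{1-r/2}$ is small, the first bound follows.

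Now take $\omega=\Lambda^{2k+\beta-r-1}$. By (3.1), $|\nabla\omega|\lesssim\Lambda^{-1}\omega$ and $|\partial_t\omega|\lesssim\Lambda^{-2}\omega$. Differentiating $k$ times and integrating by parts, we get

$$
\frac d{dt}\int\omega|\nabla^kY|^2+\eta\int\omega|\nabla^{k+1}Y|^2\le C\int\omega\big(\Lambda^{-2}|\nabla^kY|^2+|\nabla^kP|^2\big).
$$

By (3.4), (4.2) and $r<2$, we have $[P]_k\lesssim\Lambda^{-1}(1+[Y]_k)$. The right side is therefore at most $C\|Y\|_{k,\beta-r}^2+CL^{\beta-r}$. Since $Y$ is bounded, $\|Y\|_{0,\beta-r}^2\lesssim L^{\beta-r}$. Thus (3.5), with $j=k+1$ and $\alpha=\beta-r$, yields

$$
\frac d{dt}\int\omega|\nabla^kY|^2+\|Y\|_{k,\beta-r}^2\le CL^{\beta-r}.
$$

We integrate in time and use (3.6). As $\|B_0\|_{k,\beta-r}^2\lesssim L^{\beta-r}$, this proves the last bound of the lemma.

It also gives $\int\omega|\nabla^kY|^2\lesssim1$. Since $0<\beta+2-r<2$, we obtain $\|B\|_{k,\beta+2-r}\lesssim1$ from (3.5), and then $[B]_k\lesssim\Lambda^{-1}$ from (3.2). Interpolation with $[B]_0\lesssim1$ gives $[B]_{m+1}\lesssim\Lambda^{-(m+1)/k}\lesssim\Lambda^{1-r}$, by (4.1). ∎

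### 4.2. Estimates for the viscous, thermal and magnetic sources

Set

$$
\omega_k=\Lambda^{2k-3-2\sigma},\qquad\omega_0=e^{2k\zeta}\Lambda^{-3-2\sigma},\qquad\Psi(t)=L^{\beta-r}+\|B\|_{k,\beta-r}^2 .
$$

By Lemma 4, $\int_0^{t_1}\Psi\,dt\lesssim L_0^\beta$.

**Lemma 5** (Contribution of the source $F$). *Under (H),*

$$
[F]_m\lesssim\Lambda^{\delta-r},\qquad\int\omega_k\langle\nabla^kw,\nabla^kF\rangle_\theta\le C\Psi .
$$

*Proof.* Write $F=e^{-a}\mathcal Lw+F_1$. For $2\le j\le k-1$, (3.4) gives

$$
[J\times B]_j\lesssim\Lambda^{-1}[B]_3[B]_{j+1},\qquad[\,|J|^2]_j\lesssim\Lambda^{-2}[B]_3[B]_{j+1}.
$$

In $[F_1]_j$ the first of these carries the factor $\Lambda^{r-1}$, and the second carries $\theta^{-1}\asymp\Lambda^{2r-2}$. The terms $\mathcal L\bar W$, $|\nabla b|^2$ and $\theta^{-1}\tau:\nabla v$ are $O(\Lambda^{-2})$ in $[\,\cdot\,]_j$, by (3.7) and (4.2). Since $\Lambda^r\lesssim\Lambda^{2r-2}$,

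$$
[F_1]_j\lesssim e^{-a}\Lambda^{-2}\big(1+\Lambda^{2r-2}[B]_3[B]_{j+1}\big).\tag{4.3}
$$

The first claim follows from (4.3) with $j=m$, Lemma 4, and $[\mathcal Lw]_m\lesssim\Lambda^{-2}[w]_k$.

For $I'\in\{1,2,3\}^{k-1}$ put $G_{I'}=\partial_{I'}F-e^{-a}\mathcal L\partial_{I'}w$. It consists of $\partial_{I'}F_1$ and of products in which $k-2$ derivatives are distributed over $\nabla e^{-a}$ and $\mathcal Lw$. By (3.4), (4.2), (4.3) and Lemma 4,

$$
\Lambda^{k-1}[G]_0\lesssim e^{-a}\Lambda^{-2}(1+[B]_k).
$$

Let $Z=\nabla^kw$ and $\tilde Z=(0,Z_v,Z_b)$. For $I=(i,I')$ we have

$$
\partial_IF=e^{-a}\mathcal LZ_I-e^{-a}\,\partial_ia\,\mathcal L\partial_{I'}w+\partial_iG_{I'} .
$$

All three terms have zero first component. We integrate by parts in the first and third. The logarithmic gradients of $\omega_k$, $\rho$ and $\theta$ are $O(\Lambda^{-1})$. With $c_2=\min\{\mu,(\gamma-1)\kappa\}$, the integral in the lemma is therefore at most

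$$
\int\omega_k\Big(-c_2e^{-a}|\nabla\tilde Z|_\theta^2+Ce^{-a}\Lambda^{-1}|Z|_\theta|\nabla\tilde Z|_\theta+C|G|_\theta\big(|\nabla\tilde Z|_\theta+\Lambda^{-1}|Z|_\theta\big)\Big).
$$

By Young's inequality, this is bounded above by

$$
C\int\omega_k\big(e^{-a}\Lambda^{-2}|Z|_\theta^2+e^a|G|_\theta^2\big)\lesssim\int\Lambda^{\beta-r-3}\big(1+[B]_k^2\big)\lesssim\Psi .\qquad∎
$$

### 4.3. Estimates for the advective terms

Define $\mathcal E_k=\int\omega_k|\nabla^kw|_\theta^2$ and $\mathcal E_0=\int\omega_0|w|_\theta^2$. By (3.2) and (3.5), $\mathcal E_k+\mathcal E_0\asymp\|w\|_{k,-2\sigma}^2$.

**Lemma 6** (Energy can grow only through the core). *Under (H), there is $c_3>0$ such that*

$$
\frac{d\mathcal E_k}{dt}\le C\|w\|_{0,-2\sigma-r}^2+C\Psi,\qquad
\frac{d\mathcal E_0}{dt}+c_3\|w\|_{0,-2\sigma-r}^2\le CL^{-r-2\sigma}\|z\|_{L^2(Q)}^2+C\Psi .
$$

*Proof.* See Appendix A. ∎

Adding a large multiple of the second inequality to the first and integrating in time gives the following bound.

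**Corollary 1** (Global error in terms of the core error). *Under (H),*

$$
\|w(t)\|_{k,-2\sigma}^2\lesssim\|w(0)\|_{k,-2\sigma}^2+\int_0^tL^{-r-2\sigma}\|z\|_{L^2(Q)}^2\,dt'+L_0^\beta .
$$

### 4.4. Selection of the initial data

Using the real Jordan form, we equip $X_u$ with an inner product for which $\langle A_u\xi,\xi\rangle\ge-\sigma|\xi|^2$. Restrictions of functions in $C_c^\infty(\{|y|<2R_1\})$ are dense in $X$, so $\Pi$ maps them onto $X_u$. Choose a linear right inverse of this map. Undoing the rescaling of Sec. 3.4 at $t=0$, we obtain smooth perturbations $\Phi\xi$, supported in $\{|x|\le\ell\}$, whose rescaled versions have projection $\xi$. They satisfy $\|\Phi\xi\|_{k,-2\sigma}\lesssim L_0^{-\sigma}|\xi|$.

**Lemma 7** (Removal of the unstable directions). *Let $w_0$ be smooth with $\|w_0\|_{k,-2\sigma}\le L_0^{\sigma/2}$ at $t=0$. For some $\xi_*\in X_u$, the solution with data $(\bar W(0)+w_0+\Phi\xi_*,\,B_0)$ is smooth on $[0,T)$ and satisfies (H) for all $t_1<T$.*

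*Proof.* Let $z_0$ be the rescaled version of $w_0$, so that $\|z_0\|_X\lesssim L_0^{3\sigma/2}$. For $|\xi_0|\le L_0^{3\sigma/2}$ take $w(0)=w_0+\Phi(\xi_0-\Pi z_0)$, and write $\xi(s)=\Pi z(s)$. Then

$$
\xi(0)=\xi_0,\qquad\|z(0)\|_X\lesssim L_0^{3\sigma/2},\qquad\|w(0)\|_{k,-2\sigma}\lesssim L_0^{\sigma/2}.
$$

Let $t_*(\xi_0)$ be the supremum of the times $t_1<T$ such that the solution exists on $[0,t_1]$ and satisfies both (H) and

$$
|\xi|\le L^{3\sigma/2}.\tag{H$'$}
$$

*Step 1: (H) is never attained.* On such an interval, $\|z\|_{H^k(Q)}\lesssim L^\sigma$. By (3.9) and Lemma 5,

$$
\|f\|_X\lesssim L^{2\sigma}+L^\delta\lesssim L^{2\sigma}.
$$

Since $L=L_0e^{-s}$ and $\sigma_0\ge4\sigma$, Duhamel's formula gives

$$
\|(1-\Pi)z\|_X\lesssim e^{-4\sigma s}L_0^{3\sigma/2}+L^{2\sigma}\lesssim L^{3\sigma/2}.
$$

Together with (H′), this shows $\|z\|_X\lesssim L^{3\sigma/2}$. Corollary 1 and (3.6) now give $\|w\|_{k,-2\sigma}\lesssim L_0^{\sigma/2}$. For small $L_0$ we conclude that $\|w\|_{k,-2\sigma}\le\frac12L_0^{\sigma/4}$.

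*Step 2: equality in (H′) forces an immediate exit.* We have $\xi'=A_u\xi+\Pi f$. When $|\xi|=L^{3\sigma/2}$,

$$
\frac12\frac d{ds}\big(L^{-3\sigma}|\xi|^2\big)\ge\frac{3\sigma}2-\sigma-CL^{\sigma/2}>0 .
$$

*Step 3: some solution never exits.* Suppose that $t_*(\xi_0)<T$ for every $\xi_0$. By (H) and Lemma 4, $(W,B)$ is bounded in $H^k$ up to $t_*$, so the solution continues beyond $t_*$. By Step 1, equality holds in (H′) at $t_*$. By Step 2, (H′) is strict before $t_*$ and fails immediately afterwards.

Continuous dependence on the data therefore shows that $t_*$ is continuous in $\xi_0$. Moreover, $t_*=0$ when $|\xi_0|=L_0^{3\sigma/2}$. The map

$$
\xi_0\mapsto(L_0/L)^{3\sigma/2}\,\xi\,\big|_{t=t_*(\xi_0)}
$$

is then a continuous retraction of a closed finite-dimensional ball onto its boundary, which contradicts Brouwer's theorem. Hence $t_*(\xi_0)=T$ for some $\xi_0$. ∎

We can now state and prove the main theorem.

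**Theorem 1** (Implosion near every smooth state). *Let $\gamma$ have an admissible profile; this includes $\gamma=5/3$, $\gamma=7/5$ and almost every $\gamma\in(1,1+2/\sqrt3)$. Let $\mu,\eta,\kappa>0$, let $\mathbf u_0$ be any smooth state with magnetic field $B_0$, and let $\varepsilon>0$. Place the origin at any point of $\Omega$.*

*For every sufficiently small $T>0$ there is a smooth state with the same magnetic field $B_0$, equal to $\mathbf u_0$ for $|x|\ge\varepsilon$, whose solution $\mathbf u$ of (2.1) is smooth on $[0,T)$ and has the following properties.*

*(i) The solution implodes at time $T$. In a fixed neighborhood of the origin,*

$$
\Big|\frac\rho{\rho_E}-1\Big|+\Big|\frac\theta{\theta_E}-1\Big|+\frac{|v-v_E|}{c_E}\lesssim(L+|x|)^\sigma ,
$$

*and as $t\to T$,*

$$
\|\rho\|_\infty\asymp(T-t)^{-n(1-1/r)},\qquad\|\theta\|_\infty\asymp\|v\|_\infty^2\asymp(T-t)^{-2(1-1/r)}.
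$$

*(ii) The density and temperature have positive lower bounds on $\Omega\times[0,T)$, and for all $t<T$*

$$
\|\mathbf u(t)-\mathbf u_0\|_{L^1}+\|S(\mathbf u(t))-S(\mathbf u_0)\|_{L^1}+\|B(t)-B_0\|_{L^\infty}\le\varepsilon .
$$

*Proof.* For $\ell\le\min\{\varepsilon/2,1/8\}$ and small $L_0=(rT)^{1/r}$, apply Lemma 7 with $w_0=0$. Statement (i) and the lower bounds follow from (2.8), (3.7) and (4.2).

For the remaining claim we choose $\ell$ first and $L_0$ second. For each $\ell$, taking $L_0$ small ensures $|w_a|+\Lambda^{r-1}|w_v|+|w_b|+|B-B_0|\le1$. Since $\bar W$ is a convex combination of $W_E$ and $W_0$, for $|x|\le2\ell$ we then have

$$
\rho\le C_1|x|^{-n(r-1)},\qquad|v|^2+\theta\le C_1|x|^{2-2r},\qquad|a|+|b|\le C_1\big|\log|x|\big|,
$$

with $C_1$ independent of $\ell$. Thus $|\mathbf u|+|S(\mathbf u)|$ is bounded there by a fixed multiple of $|x|^{-(n+2)(r-1)}$, which is integrable by (2.7). Fix $\ell$ so that the ball $|x|\le2\ell$ contributes at most $\varepsilon/2$ to the two $L^1$ norms together.

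Outside this ball, $W-W_0=w$ tends to zero uniformly as $L_0\to0$. By Lemma 4, so does $B-B_0$ on all of $\Omega$. This proves (ii). ∎

**Remark 1.** The blow-up has finite codimension in the following sense. After any sufficiently small smooth perturbation of the data, including a divergence-free perturbation of $B_0$, adding an element of the finite-dimensional space $\Phi X_u$ to $W(0)$ restores the implosion. This follows from Lemma 7, whose constants depend on $B_0$ only through a bound on its $C^{k+1}$ norm. We do not claim that an open set of data blows up. The underlying Euler implosions are unstable [18].

### 4.5. The magnetic field and the current at the singularity

**Theorem 2** (Bounded field and unbounded current). *For the solutions constructed in Theorem 1, $B$ is bounded in $C^\alpha(\Omega)$ on $[0,T)$ for every $0<\alpha<2-r$, and it extends continuously to $t=T$. With $B_*=B(0,T)$,*

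$$
\big\|\eta J(t)-\chi v_E(t)\times B_*\big\|_{L^\infty}=O\big(L^{1-r+\sigma/2}\big)\qquad(t\to T).
$$

*In particular, $L^{r-1}J(Ly,t)\to\eta^{-1}U(y)\times B_*$ locally uniformly in $y$. If $|B_0(0)|>\varepsilon$, then $B_*\ne0$ and $\|J(t)\|_\infty\asymp(T-t)^{-(1-1/r)}$.*

*Proof.* In this proof the constants may depend on $L_0$. Given $\alpha<2-r$, choose $q$ with $r-1<3/q<1-\alpha$. Then $v\times B$ is bounded in $L^q$ uniformly in time. For $0<h\le1$,

$$
\|\nabla e^{\eta h\Delta}\|_{L^q\to C^\alpha}\lesssim h^{-(1+\alpha+3/q)/2},
$$

which is integrable in $h$. Duhamel's formula gives the $C^\alpha$ bound.

Let $B_\epsilon$ be the spatial mollification of $B$ at scale $\epsilon$. Then $\|B-B_\epsilon\|_\infty\lesssim\epsilon^\alpha$, and the induction equation gives

$$
\|\partial_tB_\epsilon\|_\infty\lesssim\epsilon^{\alpha-2}+\epsilon^{-1-3/q}\lesssim\epsilon^{\alpha-2}.
$$

Taking $\epsilon=|t-t'|^{1/2}$ yields $\|B(t)-B(t')\|_\infty\lesssim|t-t'|^{\alpha/2}$. So $B$ extends to $t=T$, and the choice $\alpha=2\sigma$ gives $|B-B_*|\lesssim\Lambda^\sigma$.

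The radial field $\chi v_E$ is curl-free, so $V=\chi v_E\times B_*$ is divergence-free. Hence $\Xi=\eta J-V$ solves

$$
\partial_t\Xi-\eta\Delta\Xi=\eta\operatorname{curl}\operatorname{curl}P_*-\partial_tV,\qquad P_*=(v-\chi v_E)\times B+\chi v_E\times(B-B_*).
$$

We estimate the two Duhamel integrals at a fixed time $t$ and write $L=L(t)$. For all $t'\le t$, (4.2) and Lemma 4 give

$$
\|P_*(t')\|_\infty\lesssim L^{1-r+\sigma},\qquad\|\nabla P_*(t')\|_\infty\lesssim L^{1-2r}\le L^{-3}.
$$

The first integral is therefore bounded by

$$
C\int_0^1\min\{h^{-1}L^{1-r+\sigma},\,h^{-1/2}L^{-3}\}\,dh\lesssim1+L^{1-r+\sigma}|\log L|,
$$

where we split at $h=L^6$.

For the second, the Euler equations give $|\partial_tV(t')|\lesssim\Lambda^{1-2r}\lesssim L^{1-r+\sigma}|x|^{-r-\sigma}$. Since $r+\sigma<2$, the last factor lies in $L^{q_1}$ for some $q_1>3/2$. The norm $\|e^{\eta h\Delta}\|_{L^{q_1}\to L^\infty}\lesssim h^{-3/(2q_1)}$ is integrable, so this integral is $O(L^{1-r+\sigma})$.

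As $\Xi(0)$ is bounded, the estimate for $J$ follows. Finally, $|B_*-B_0(0)|\le\varepsilon$ by Theorem 1, and $U\times B_*\not\equiv0$ whenever $B_*\neq0$. ∎

**Remark 2.** Huang and Li [19] proved that strong solutions continue as long as the density is bounded and the velocity satisfies a Serrin condition. The solutions above have a bounded magnetic field and $v\in L^\infty(0,T;L^q)$ for some $q>3$. The hypothesis on the density therefore cannot be dropped from a periodic criterion of this type.

## 5. Consequences for numerical approximations

**Corollary 2** (No mesh-independent pointwise stability). *Let $\mathbf u$ be a solution from Theorem 1, and let $3/(n(r-1))<q\le\infty$. Let $\rho_h$ be any approximate densities such that $\rho_h(t)\to\rho(t)$ in distributions as $h\to0$, for each $t<T$. Then*

$$
\lim_{h\to0}\ \sup_{t<T}\|\rho_h(t)\|_{L^q}=\infty .
$$

*For $\gamma=5/3$, every $q>2+\sqrt3$ is covered by a suitable choice of profile.*

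*Proof.* Theorem 1(i) gives $\|\rho(t)\|_{L^q}\gtrsim L^{3/q-n(r-1)}\to\infty$. By lower semicontinuity of the norm,

$$
\liminf_{h\to0}\ \sup_{t'<T}\|\rho_h(t')\|_{L^q}\ge\|\rho(t)\|_{L^q}\qquad\text{for each }t<T.
$$

For $\gamma=5/3$ the threshold is $1/(r-1)$, which tends to $2+\sqrt3$ along the profiles of [14]. ∎

**Remark 3.** The corollary assumes only that the method converges while the exact solution is smooth. It thus applies regardless of the fluxes, limiters, divergence cleaning or time integration. The state $\mathbf u_0$ may be a uniform magnetized plasma at rest, and the total entropy production before blow-up is at most $2\varepsilon$. The corollary does not rule out positivity and a discrete entropy inequality on each mesh. It shows that these properties cannot yield upper bounds that are uniform under refinement.

## 6. Conclusions

We have shown that smooth solutions of the periodic resistive MHD equations can blow up although viscosity, heat conduction and resistivity are all positive. Blow-up occurs for every smooth initial magnetic field, and arbitrarily close to every smooth state in the quantities that an entropy analysis controls. Resistivity keeps the magnetic field Hölder continuous, but it does not prevent the density, temperature, velocity and current from diverging.

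For convergent methods, mesh-independent pointwise stability for general smooth data is therefore impossible. The singularities constructed here keep the density and temperature away from zero. Whether smooth solutions of (2.1) can also lose positivity, and whether an open set of data can blow up, are not decided by this work.

## Appendix A. Proof of Lemma 6 (Energy can grow only through the core)

The linear part of $H$ in (3.8) is the matrix multiplication

$$
H_1w=w_v\cdot\nabla\bar W+\big(0,\ \bar\theta w_b\nabla(\bar a+\bar b),\ 0\big).
$$

By (3.4) and (3.7), $[H-H_1w]_k\lesssim\Lambda^{-r}[w]_k^2$, and pointwise $|H-H_1w|_\theta\lesssim\Lambda^{-r}|w|_\theta^2$. Let $|H_1|$ be the operator norm of $H_1$ with respect to $|\cdot|_\theta$.

On $\{|x|\le\ell\}$ we have $\bar W=W_E$, and $\frac12\le\theta/\bar\theta\le2$ for small $L_0$. By (2.5) and (3.1), there is a constant $C_0$, depending only on the profile, such that on this set

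$$
5\,\frac{|D_E\Lambda|+c_E|\nabla\Lambda|}{\Lambda}+\gamma|\operatorname{div}v_E|+2|H_1|\le C_0\Lambda^{-r}.\tag{A.1}
$$

This is the constant in (4.1). On the same set, (4.2) gives

$$
|v-v_E|+|c-c_E|+\Lambda|\nabla(v-v_E)|+\Lambda|\nabla(c-c_E)|\lesssim L_0^{\sigma/4}\Lambda^{1-r}.\tag{A.2}
$$

On all of $\Omega$, the temperature equation and Lemma 5 give

$$
|Db|\le(\gamma-1)|\operatorname{div}v|+C\Lambda^{\delta-r}.\tag{A.3}
$$

**The highest derivatives.** Let $Z=\nabla^kw$. Differentiating (3.8) yields

$$
DZ+N_\theta Z=-\Gamma_kw-H_1Z+\nabla^kF-\nabla^k\mathcal R-\tilde G .
$$

The remainder $\tilde G$ is a sum of terms of the following forms, with $2\le j\le k$:

- $\nabla^jv\,\nabla^{k+1-j}w$;
- $\big(0,\ \nabla^j\theta\,\nabla^{k+1-j}(w_a+w_b),\ 0\big)$;
- $\nabla^k(H_1w)-H_1Z$ and $\nabla^k(H-H_1w)$.

Insert $v=\bar v+w_v$ and $\theta=\bar\theta+\bar\theta(e^{w_b}-1)$. The terms that are linear in $w$ contain at most $k-1$ derivatives of $w$ and are estimated by (3.7). In the remaining terms of the first two types, $k-1$ derivatives are distributed over two first-order gradients, so (3.4) applies. Altogether,

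$$
\Lambda^k[\tilde G]_0\lesssim\Lambda^{-r}\big([w]_{k-1}+[w]_k^2\big).\tag{A.4}
$$

We apply (2.3) with $\omega=\omega_k$ and use Lemma 1(b). The coefficient of $\omega_k|Z|_\theta^2$ is at most

$$
\mathcal C_k=(2k-3-2\sigma)\frac{D\Lambda+c|\nabla\Lambda|}\Lambda-2k\big(\lambda(\nabla v)-|\nabla c|\big)+|\operatorname{div}v|+|Db|+2|H_1| .
$$

For $|x|\le\ell$, Lemma 2, (A.1)–(A.3) and (4.1) show that

$$
\mathcal C_k\le\big(C_0-2k\nu+CL_0^{\sigma/4}\big)\Lambda^{-r}+C\Lambda^{\delta-r}\le-2\Lambda^{-r}+C\Lambda^{\delta-r}.
$$

For $|x|\ge\ell$ we have $\Lambda\asymp1$ and $\mathcal C_k\le C$, so the last bound also holds there with a larger $C$.

The term $C\Lambda^{\delta-r}$ and the bounded source $\nabla^k\mathcal R$ contribute at most $C\int\Lambda^{\beta-r-3}\lesssim\Psi$. Lemma 5 handles $\nabla^kF$. Writing $\alpha=-2\sigma-r$ and using (A.4) and (4.2), we obtain

$$
\frac{d\mathcal E_k}{dt}\le-2\int\Lambda^{-r}\omega_k|Z|_\theta^2+C\|w\|_{k,\alpha}\Big(\|w\|_{k-1,\alpha}+L_0^{\sigma/4}\|w\|_{k,\alpha}\Big)+C\Psi .
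$$

By (3.2), (3.5) and Young's inequality, for small $L_0$ the middle term is at most $\int\Lambda^{-r}\omega_k|Z|_\theta^2+C\|w\|_{0,\alpha}^2$. This proves the first inequality of the lemma.

**The undifferentiated equation.** We apply (2.3) to (3.8) with $\omega=\omega_0$. Including the contribution of $H$, the coefficient of $\omega_0|w|_\theta^2$ is at most

$$
\mathcal C_0=2k\,(D\zeta+c|\nabla\zeta|)+5\,\frac{|D\Lambda|+c|\nabla\Lambda|}\Lambda+|\operatorname{div}v|+|Db|+2|H_1|+CL_0^{\sigma/4}\Lambda^{-r}.
$$

We argue as before, now with the second inequality of Lemma 2. On all of $\Omega$ this gives

$$
\mathcal C_0\le-2\Lambda^{-r}+C\Lambda^{-r}\mathbf 1_{\{|x|<R_1L\}}+C\Lambda^{\delta-r}.
$$

Since $0<\zeta\le1$, the first term yields $-c_3\|w\|_{0,-2\sigma-r}^2$. On $\{|x|<R_1L\}$ we have $\Lambda\asymp L$, so the second term contributes at most $CL^{-r-2\sigma}\|z\|_{L^2(Q)}^2$. Finally, $|w|_\theta\lesssim1$ and $|F|_\theta+|\mathcal R|_\theta\lesssim\Lambda^{\delta-r}$. The third term and the sources therefore contribute at most $C\int\Lambda^{\beta-r-3}\lesssim\Psi$. This proves the second inequality. ∎
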